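\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}

\title{Taut Foliations for Knots admitting a Gabai Polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a non-trivial knot in $S^3$ has a minimal genus Seifert surface whose exterior has compressible boundary. We prove that every surgery on the knot with slope in $(-1,1)$ carries a co-oriented taut foliation. This establishes a conjecture of Li and Roberts for these knots. They include all small knots, and all knots with a minimal genus Seifert surface that is free or is a non-trivial Murasugi sum.
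\end{abstract}

\section{Introduction}

Which Dehn surgeries on a non-trivial knot $K\subset S^3$ carry taut foliations? Let $M$ be the exterior of $K$ and $M(r)$ the result of $r$-surgery. Gabai \cite{Gab87} showed that $M(0)$ always does. Motivated by Property P, Dasbach and Li \cite{DL} found essential laminations in $M(r)$ for all $r\in(-2,2)$, provided that $K$ is not a trefoil and has a minimal genus Seifert surface with two Gabai disks meeting in at most one point. A Gabai disk has embedded boundary on the surface and meets the knot only twice, so this is a restrictive condition.

Property P is now a theorem of Kronheimer and Mrowka \cite{KM}, but the L-space conjecture \cite{BGW,Juh} has renewed interest in the foliations themselves. Explicit intervals of slopes are known for special families. Roberts \cite{Rob1,Rob2} obtained $(-\infty,1)$ or $(-1,\infty)$ for fibred hyperbolic knots. Nie \cite{Nie}, extending work of Krishna \cite{Kri}, obtained $(-\infty,2g-1)$ for positive braid knots of genus $g$. Delman and Roberts \cite{DR20,DR21} obtained all finite slopes for certain plumbings and connected sums. Massoni and Zung \cite{MZ} describe the structure of the set of slopes of foliations transverse to a fixed flow.

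For an arbitrary knot, Li and Roberts \cite{LR} constructed taut foliations for all slopes in some interval around $0$. Their interval depends on a sutured manifold hierarchy, and they give no lower bound on its size. They conjectured that $(-1,1)$ always works \cite[Conjecture 1.9]{LR}.

We prove this conjecture whenever the exterior of some minimal genus Seifert surface contains an essential disk. We call such a disk a Gabai polygon. In contrast to \cite{DL}, one disk suffices, it may meet the knot any number of times, and its boundary may cross itself when projected to the surface. It need not give a taut sutured manifold decomposition either. The interval $(-1,1)$ is the largest possible for this class of knots, because each trefoil has a surgery of slope $1$ or $-1$ with finite fundamental group.

As applications, we obtain the conjecture for all small knots, and left-orderability of $\pi_1(M(1/n))$ for $|n|\ge2$ for every knot with a Gabai polygon. We also show that $n$ disjoint Gabai disks give essential laminations for all $r\in(-n,n)$.

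We do not prove the conjecture in full. It remains open for knots all of whose minimal genus Seifert surfaces are \emph{totally knotted} in the sense of \cite{OT}, that is, have $\partial$-irreducible exterior. Nor do we decide whether one polygon gives the interval $(-2,2)$ for knots other than the trefoils.

\section{The tools}

Throughout, $K$ is non-trivial and $S\subset M$ is a minimal genus Seifert surface. We use three tools: Gabai's foliations, Heegaard splittings, and an order on arcs.

All foliations are co-oriented. Those that we construct are topological; their leaves can be smoothed by \cite{Cal}. A foliation is \emph{taut} if every leaf meets a closed transversal. We say that a rational slope $r$ is \emph{realized} if $M$ has a foliation that meets $\partial M$ transversely in circles of slope $r$ and extends by meridian disks to a taut foliation of $M(r)$.

\begin{theorem}[Gabai]\label{gabai}
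\begin{enumerate}
\item[(a)] $M$ has a smooth taut foliation that has $S$ as a leaf, is transverse to $\partial M$, and has no Reeb annuli on $\partial M$ \cite[Theorem 5.5]{Gab83}.
\item[(b)] The slope $0$ is realized \cite{Gab87}.
\end{enumerate}
\end{theorem}

By Novikov's theorem \cite{Nov}, the leaves of the foliation in (a) are $\pi_1$-injective. So a simple closed curve in a leaf that is null-homotopic in $M$ bounds a disk in that leaf. By Reeb stability, this disk has a neighborhood foliated as a product.

\begin{theorem}\label{heegaard}
\begin{enumerate}
\item[(a)] A Heegaard surface of genus at least two in $S^3$ contains an essential curve that bounds a disk on each side \cite{Wal}.
\item[(b)] Let $N=V\cup_\Sigma W$ be a Heegaard splitting into a handlebody $V$ and a compression body $W$. If $\partial N$ is compressible in $N$, then $N$ contains an essential disk or sphere that meets $\Sigma$ in one circle and misses a complete disk system of $W$ \cite[Lemma 1.1]{CG}.
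\end{enumerate}
\end{theorem}

The order on arcs is the one used by Honda, Kazez and Mati\'c \cite{HKM}. Give $S$ a hyperbolic metric with geodesic boundary, and orient $\partial S$. We refer to the positive direction of $\partial S$ as \emph{right}. Fix a boundary line $z_0$ of the universal cover $\widetilde S$, and let $\Omega$ be the set of all other boundary lines. Each $z\in\Omega$ is joined to $z_0$ by a unique common perpendicular. We order $\Omega$ by the feet of these perpendiculars on $z_0$. Let $\tau$ be the deck transformation that moves $z_0$ one turn to the right. It preserves the order.

A \emph{lifted arc} is an oriented essential simple arc in $S$ together with a lift that starts on $z_0$. Up to isotopy, with the endpoints free to slide, it is determined by the element of $\Omega$ on which the lift ends, and we identify the two. If the lifts $x$ and $y$ are disjoint and $x$ starts to the left of $y$, then $x\le y$.

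\section{Gabai Polygons}

Let $P=S\times[0,1]$ be a neighborhood of the Seifert surface in $S^3$, with $K=\partial S\times\{1/2\}$. Put $S_i=S\times\{i\}$ and $A=\partial S\times[0,1]$, and let $X$ be the closure of $S^3-P$.

If we separate $X$ from $P$ along $A$, but leave them glued along $S_0\cup S_1$, we obtain a model of $M$. In this model the two copies of a vertical arc $\{p\}\times[0,1]$ form a meridian $\mu$. We orient $\mu$ so that it runs through $P$ from $S_0$ to $S_1$ and through $X$ from $S_1$ to $S_0$. We orient $\lambda=\partial S$ so that $p\mu+q\lambda$ has slope $p/q$. The opposite orientation of $\partial S$ reverses both the order on $\Omega$ and the signs of slopes. Hence every argument for positive slopes has a counterpart for negative slopes.

\begin{definition}
A \emph{Gabai polygon} for $S$ is a properly embedded disk $E\subset X$ whose boundary is essential in $\partial X$.
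\end{definition}

We always take $\partial E$ to meet $K$ minimally. It then consists of $2k$ vertical arcs in $A$, which we call \emph{posts}, joined by essential arcs that lie alternately in $S_0$ and $S_1$. We have $k\geq1$ since $S$ is incompressible. If $k=1$, then $E$ is a \emph{product disk}. A Gabai disk in the sense of \cite{DL} is a product disk whose two arcs have disjoint interiors in $S$.

We use the same letter $v$ for a post and for a point of $z_0$ lying over it. The arcs of $\partial E$ in $S_0$ and $S_1$ that start at the post $v$ give lifted arcs $a_v$ and $b_v$, respectively. Note that $a_{\tau v}=\tau a_v$ and $b_{\tau v}=\tau b_v$. The same terminology applies to essential disks in $P$.

\begin{theorem}\label{main}
If a minimal genus Seifert surface of a non-trivial knot $K\subset S^3$ admits a Gabai polygon, then every rational slope $r\in(-1,1)$ is realized. In particular, $M(r)$ has a co-oriented taut foliation.
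\end{theorem}

For a product disk the proof gives more.

\begin{theorem}\label{product}
Let $v$ be a post of a product disk. If $a_v<b_v$, then every positive rational slope is realized. If $a_v>b_v$, then every negative rational slope is realized.
\end{theorem}

Both theorems are proved in Section \ref{proofs}.

\section{Applications}

\subsection{Small knots, free surfaces and Murasugi sums}

\begin{corollary}\label{classes}
Every rational slope in $(-1,1)$ is realized in each of the following cases.
\begin{enumerate}
\item $K$ has genus $g$, and $M$ contains no closed incompressible surface of genus $2g$. In particular, this holds if $K$ is small.
\item $K$ has a minimal genus Seifert surface that is free. In particular, this holds if Seifert's algorithm gives a minimal genus surface for some diagram of $K$.
\item $K$ has a minimal genus Seifert surface that is a Murasugi sum of two surfaces, neither of them a disk.
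\end{enumerate}
\end{corollary}

\begin{proof}
Since $S$ is incompressible, $\pi_1(X)$ injects into $\pi_1(M)$. If there is no Gabai polygon, then $\partial X$, pushed into $X$, is therefore a closed incompressible surface of genus $2g$ in $M$. This proves (1). In case (2), $X$ is a handlebody. In case (3), the part of the summing sphere outside $P$ is a disk in $X$ whose boundary divides $\partial X$ into two surfaces of positive genus.
\end{proof}

\subsection{Homology spheres}

\begin{corollary}
If $S$ admits a Gabai polygon and $|n|\ge2$, then $M(1/n)$ has a co-oriented taut foliation and a left-orderable fundamental group.
\end{corollary}

\begin{proof}
An integral homology sphere with a co-oriented taut foliation has left-orderable fundamental group \cite{BB}.
\end{proof}

The corresponding statement in \cite{LR} requires $|n|$ to exceed a constant that depends on the knot.

\subsection{Product disks and Gabai disks}

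Suppose that a product disk has $a_v=b_v$. Then it closes up through $P$ to an essential annulus in $M$ with meridional boundary, and $K$ is composite. So Theorems \ref{main} and \ref{product} give the following extension of Roberts' theorem to knots that need not be fibred.

\begin{corollary}
If $K$ is prime and $S$ admits a product disk, then all rational slopes in $(-\infty,1)$ are realized, or all rational slopes in $(-1,\infty)$ are.
\end{corollary}

Additional Gabai disks widen the interval. Here we combine Theorem \ref{product} with the branched surface argument of \cite{DL}, which treats $n=2$. We use the following theorem of Li \cite[Theorem 2.2]{Li}. Let $B\subset M$ be a laminar branched surface that carries no torus, with $\partial M-\partial B$ a union of bigons. If $\partial B$ fully carries the slope $r$, then $M(r)$ contains an essential lamination.

\begin{theorem}
If $S$ admits $n\geq1$ pairwise disjoint Gabai disks, then $M(r)$ contains an essential lamination for every rational $r\in(-n,n)$.
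\end{theorem}

\begin{proof}
If $K$ is composite, then $M(r)$ contains an incompressible torus \cite{Gor}. So let $K$ be prime. By symmetry and Theorem \ref{gabai}(b) we may take $r>0$. By Theorem \ref{product} we may assume that $a_v>b_v$ at all $2n$ posts. Sliding the endpoints of the arcs in $S_0$ slightly to the right then makes all $2n$ arcs disjoint in $S$.

Cut $S$ along these arcs and follow the new boundary to the right. On reaching a post, we run along one arc of its disk, cross the short gap at the other post, return along the second arc, and continue just beyond the first post. So the cut surface has one boundary circle, and it is connected.

Co-orient the disks, and let $B$ be the branched surface that they form with $S$. The branch directions point out of the disks. The only other sector contains both sides of every branch arc. Hence there is no sink disk or half sink disk, and the only compact surfaces carried by $B$ are unions of copies of $S$. The complement of $B$ is obtained from $X$ by decomposing along product disks, so it is taut \cite{Gab83}. As in \cite{DL}, it follows that $B$ is laminar, and $\partial M-\partial B$ consists of bigons.

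When we travel to the right on $\partial B$, one post of each disk leads upwards. Taking these $n$ branches in cyclic order gives a curve in the class $n\mu+\lambda$. The track also carries $\lambda$, and every branch lies on a closed carried curve. So it fully carries every rational slope in $(0,n)$.
\end{proof}

\section{Taut foliations and Gabai polygons}\label{proofs}

Take the foliation of Theorem \ref{gabai}(a), and thicken its leaf $S$ to the product $P$. This gives a taut foliation $\F$ of $M=X\cup P$ that is smooth on $X$ and consists of the levels $S\times\{t\}$ on $P$. As there are no Reeb annuli on $\partial M$, we may assume that the vertical arcs are transverse to $\F$. On $\partial M$, \emph{up} refers to the direction of $\mu$, and \emph{right} to the direction along the leaves that agrees with $\lambda$.

We will cut $\F$ along a cyclic chain of rectangles and reglue it with a shear. This follows the approach of Roberts \cite{Rob1,Rob2}, who builds such chains from product disks when $K$ is fibred. Two new points arise. We must carry the chain across $X$ when $X$ is not a product, and we must bound how far it winds around $\partial M$. We begin with the bound, which is the only place where we need the ambient manifold to be $S^3$.

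\subsection{Choosing the polygon}

\begin{lemma}\label{bound}
If $S$ admits a Gabai polygon, then it admits one with $a_v<\tau b_v$ at every post $v$.
\end{lemma}

\begin{proof}
We first find essential disks $D\subset P$ and $E\subset X$ with disjoint boundaries. Let $W\subset X$ be a maximal compression body with $\partial_+W=\partial X$. It is non-trivial by hypothesis. If $W=X$, we use Theorem \ref{heegaard}(a). Otherwise $\partial_-W$ is non-empty and incompressible in $X$. Since $S^3$ contains no closed incompressible surface, $\partial_-W$ compresses in $P\cup W$. The disk or sphere given by Theorem \ref{heegaard}(b) meets $P$ in an essential disk $D$, and we take $E$ from the disk system of $W$. Isotope $\partial D\cup\partial E$ to meet $K$ minimally, keeping the two curves disjoint.

Next we claim that if $a_u\ge b_u$ at every post $u$ of $D$, then $a_u=b_u$ at every post of $D$. The curve $\partial D$ projects to a null-homotopic loop in $S$. Its lift is a closed polygon whose consecutive vertices lie on boundary lines $z_1,\dots,z_{2j}$, with $z_i\neq z_{i+1}$. Let $e_i$ be the edge from $z_i$ to $z_{i+1}$, numbered so that $e_i$ comes from $S_0$ when $i$ is even.

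Compactify $\widetilde S$ to a disk, give its boundary circle length one, and mark a point on each boundary line. Let $\ell_i\in(0,1)$ be the length of the positively oriented arc from the mark at the even vertex of $e_i$ to the mark at its odd vertex. The inequality $a_u\ge b_u$ at the vertex $z_i$ says that, going positively around the circle from $z_i$, we meet the far end of the $S_0$-edge no later than the far end of the $S_1$-edge. For even $i$ this reads $\ell_i\le\ell_{i-1}$. For odd $i$ it reads $1-\ell_{i-1}\le1-\ell_i$, which is the same inequality. A non-increasing cyclic sequence is constant, so $z_{i-1}=z_{i+1}$ for all $i$. This proves the claim.

Now suppose that $a_v\ge\tau b_v$ at a post $v$ of $E$. Lift each post $u$ of $D$ so that $v<u<\tau v$. Since $\partial D$ and $\partial E$ are disjoint,
\[
a_u\ \ge\ a_v\ \ge\ \tau b_v\ =\ b_{\tau v}\ \ge\ b_u .
\]
By the claim these are all equalities, so $a_u=a_v$ for every post $u$ of $D$. Apply this to the two ends of one arc of $\partial D\cap S_0$. We obtain a deck transformation that interchanges $z_0$ and $a_v$. It fixes the midpoint of their common perpendicular, which is impossible.
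\end{proof}

\subsection{Crossing $X$}

\begin{definition}
A \emph{fence} is an embedded rectangle $[0,1]\times J\subset M$, with $J$ a compact interval, that meets $\partial M$ in $\{0,1\}\times J$. Each arc $[0,1]\times\{t\}$ is required to lie in a leaf of $\F$, and each arc $\{s\}\times J$ to be a positive transversal. We call $\{0\}\times J$ the \emph{front edge} and $\{1\}\times J$ the \emph{back edge}.

A \emph{staircase} is a sequence of disjoint fences $\Phi_i$ together with disjoint rectangles $R_i\subset\partial M$, called \emph{treads}, which $\F$ foliates as products. The left side of $R_i$ is a segment at the top of the front edge of $\Phi_i$. Its right side is a segment at the bottom of the front edge of $\Phi_{i+1}$. It meets the fences nowhere else. The staircase is \emph{closed} if the sequence is cyclic.
\end{definition}

Call a post $v$ of a Gabai polygon \emph{good} if there is a staircase in $X$ that starts with the arc $b_v\subset S_1$, ends with the arc $a_v\subset S_0$, and has its front edges and treads in a thin neighborhood of $v$.

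\begin{lemma}\label{good}
Every Gabai polygon $E$ has a good post. Both posts of a product disk are good.
\end{lemma}

\begin{proof}
The statement depends only on $\partial E$. Consider disks in $X$ with this boundary that are transverse to $\F$ along the boundary and whose tangencies are non-degenerate and lie in distinct leaves. Take $E$ to be one with the fewest tangencies.

\medskip\noindent\emph{There are no centers.} This is the argument of Roussarie and Thurston \cite{Rou,Thu}, which we include because our disk has corners. Each closed leaf or saddle loop of the induced foliation of $E$ bounds a disk in a leaf of $\F$, which we call its cap. In particular it has trivial holonomy. Suppose that the cap of a closed leaf $c$ has interior disjoint from $E$. We may then swap the subdisk of $E$ bounded by $c$ for a copy of the cap, pushed off its leaf so that it has a single center. By minimality,
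\begin{equation}\label{one}
\text{the subdisk of $E$ bounded by such a leaf $c$ has exactly one tangency.}
\end{equation}

Suppose that $E$ has a center. The family of closed leaves around it can only end at a loop $\ell$ based at a saddle $s$. Let $\Delta$ be the cap of $\ell$. If $\Delta$ contains the other two separatrices at $s$, then these form a second loop, and we take that loop for $\ell$. Now $\Delta$ occupies one quadrant at $s$, and its interior meets $E$ in circles. Remove these circles by swaps, starting with an innermost one. By \eqref{one}, no swap removes $s$ or changes the number of tangencies.

Let $E_\ell$ be the subdisk of $E$ bounded by $\ell$. Suppose that it occupies three quadrants at $s$. Then a closed leaf just outside $\ell$ has a cap near $\Delta$ with interior disjoint from $E$, and it encloses both $s$ and a center. This contradicts \eqref{one}. So $E_\ell$ occupies one quadrant. Replace it by a low dome over $\Delta$ with one center, and flatten the dome to cancel this center against $s$. This contradicts minimality.

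\medskip\noindent\emph{Counting saddles.} Let $E$ have $2k$ posts. Its double along the arcs in $S_0\cup S_1$ is a sphere with $2k$ holes, and the doubled foliation is transverse to the boundary. So $E$ has $k-1$ saddles. There are no closed leaves or loops, since these would enclose a center. By the Poincar\'e--Bendixson theorem, all leaves and separatrices end on posts.

The foliation of $E$ is orientable, and along each post it either always enters or always leaves. It follows that the four separatrices of a saddle end on four different posts. Indeed, adjacent separatrices have opposite directions. If two opposite separatrices ended on one post, they would trap a third, which would have to end on that post with the wrong direction.

A saddle and its separatrices form a cross in a leaf of $\F$. Choose a box $N\times[-1,1]$ around the cross, foliated by the levels $N\times\{t\}$, where $N$ is a regular neighborhood of the cross in its leaf. Take the boxes so thin that they are disjoint and meet $E$ only near the crosses. For $t<0$, the level $N\times\{t\}$ meets $E$ in two arcs that join the four arms of $N$ in adjacent pairs. For $t>0$ the arms are paired the other way. So an arc entering along a given arm turns one way below the saddle and the other way above it.

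Call the end of an arm \emph{bad} if the arc turns right below the saddle and left above it. Adjacent arms behave oppositely, so each saddle has exactly two bad ends. There are thus $2k-2$ bad ends on $2k$ posts, and some post $v$ has none. If $k=1$, this holds for both posts.

\medskip\noindent\emph{The staircase.} The separatrices that end on $v$ divide it into intervals. The leaves of $E$ that start in these intervals form disjoint bands. The lowest band begins with $b_v$ and the highest ends with $a_v$.

Consider a saddle with an arm on $v$. The band below it turns left and the band above it turns right. Hence we can choose disjoint arcs $y_-,y_+\subset N$, turning left and right respectively, with $y_-$ starting to the left of $y_+$. Over the levels $[-1,-\frac12]$, isotope the arc of the lower band to $y_-$, and continue it as $y_-\times[-\frac12,\frac12]$. Likewise continue the upper band downwards so that it ends in $y_+\times[-\frac12,\frac12]$.

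No other band from $v$ enters the box, because the other three arms end on other posts. The rectangle between the starting points of $y_-$ and $y_+$ is a tread. Doing this at every saddle with an arm on $v$ gives the required staircase.
\end{proof}

\begin{remark}\rm
Ito and Kawamuro \cite{IK} use a similar count of saddles to estimate fractional Dehn twist coefficients of open books. The count needs a disk. For a surface of Euler characteristic $\chi\le0$ with $2k$ posts it gives $2k-2\chi$ bad ends, so it does not reach totally knotted Seifert surfaces.
\end{remark}

\subsection{Crossing $P$}

A pair $(x,y)$ of lifted arcs is a \emph{step} if they have representatives with the following properties. Their projections to $S$ are disjoint, $y$ starts to the right of $x$ on $z_0$, and no point between the two starting points lies over an endpoint of either arc. Write $x^0$ and $x^1$ for the initial and terminal points of $x$ on $\partial S$. The endpoints of a step occur in one of the cyclic orders
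\[
x^0,y^0,x^1,y^1\qquad\text{or}\qquad x^0,y^0,y^1,x^1 .
\]
In the first case we call the step \emph{alternating}. Taking a parallel copy shows that $(x,x)$ is a step.

The next lemma is a variant of results in \cite{Rob2,HKM}.

\begin{lemma}\label{steps}
Lifted arcs $x<y$ can be joined by a finite sequence of steps, at least two of which are alternating.
\end{lemma}

\begin{proof}
Suppose first that $x$ and $y$ can be made disjoint in $S$. Extend them to a system of disjoint essential arcs that cuts $S$ into disks. Consecutive endpoints on $\partial S$ belong to different arcs of the system, since otherwise an arc would cut off a disk. So the lifts that start on $z_0$, listed from $x$ to $y$, form a sequence of steps.

In general we induct on the number of intersections in $S$. Represent $x$ and $y$ by geodesics perpendicular to the boundary, which intersect minimally. Follow the lift of $y$ to its first crossing with a lift $x'$ of $x$. Turn left there and follow $x'$ to its end. Call the resulting path $w$.

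Perpendiculars to a common boundary line are disjoint. So $x'$ ends neither on $z_0$ nor on the terminal line of $y$, and $x'$ is disjoint from the chosen lift of $x$ and lies to its right. Hence $x\le w<y$. The projection of $w$ is simple. It can be pushed off $x$, and it then meets $y$ in fewer points than $x$ does. So we can join $x$ to $w$ by the first case, and $w$ to $y$ by induction.

Some step in the sequence joins different elements of $\Omega$. Rename it $(x,y)$, and suppose that it is not alternating. Let $U$ be the component of $S-(x\cup y)$ that contains the boundary interval $(x^0,y^0)$. It also contains $(y^1,x^1)$.

If $U$ contains $(y^0,y^1)$ or $(x^1,x^0)$, choose an arc $w\subset U$ from $(x^0,y^0)$ to that interval. Then $(x,w)$ and $(w,y)$ are steps, and one of them is alternating. Otherwise $U$ has connected boundary. It is not a disk, since $x\ne y$, so it has positive genus. It therefore contains an alternating step $(w,w')$ made of arcs from $(x^0,y^0)$ to $(y^1,x^1)$, and we use the sequence $x,w,w',y$.

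Finally, if $(x,y)$ is alternating, then $S-(x\cup y)$ is connected. An arc $w$ in it from $(x^0,y^0)$ to $(x^1,y^1)$ gives two alternating steps $(x,w)$ and $(w,y)$.
\end{proof}

\subsection{Shearing}

Let $[0,1]\times J$ be a fence and $f$ an increasing homeomorphism of $J$. Cut $M$ along the fence and reglue by $\mathrm{id}\times f$. The manifold is still $M$, and $\F$ becomes a new co-oriented foliation transverse to $\partial M$. We call this \emph{shearing by $f$}. We choose the convention so that a boundary leaf travelling to the right has its height changed by $f$ at the front edge and by $f^{-1}$ at the back edge.

\begin{proposition}\label{shear}
Let $v$ be a good post of a Gabai polygon. If $a_v<\tau b_v$, then every rational slope in $(0,1)$ is realized. If $a_v<b_v$, then every rational slope in $(0,\infty)$ is realized.
\end{proposition}

\begin{proof}
Let $n=1$ in the first case and $n=0$ in the second.

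\medskip\noindent\emph{Step 1: a closed staircase.} Lemma \ref{steps} gives steps $a_v=x_0,x_1,\dots,x_N=\tau^nb_v$. By adding steps of the form $(x,x)$, we may assume that two of the steps other than the first and last are alternating.

Cover $[0,1]$ by intervals $J_0,\dots,J_N$, in increasing order, such that consecutive intervals overlap and the others are disjoint. Over $J_{i-1}\cap J_i$, place the disjoint representatives of the step $(x_{i-1},x_i)$. Over the rest of $J_i$, move $x_i$ by an isotopy from one of its representatives to the next. At the levels $0$ and $1$, use the given arcs of $\partial E$. The traces of these arcs form a staircase in $P$.

The isotopies carry the chosen lifts to one another, because no non-trivial deck transformation preserves two boundary lines. So the lifted front edges and treads lead from $v$ to $\tau^nv$. Join the first and last fences to the staircase in $X$ given by the good post. The result is a closed staircase whose front edges and treads run around $\partial M$ in the class
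\[
C=\mu+n\lambda .
\]
Denote the fences of the two alternating steps by $(\alpha,\beta)$ and $(\alpha',\beta')$, with the lower fence listed first.

\medskip\noindent\emph{Step 2: a closed transversal.} We construct a simple closed transversal $m\subset\partial M$ that misses all fences and meets no tread except the one between $\alpha$ and $\beta$.

Start by crossing that tread from bottom to top. Continue upwards just to the left of the front edges and treads, until reaching levels of $P$ just below $\beta'$ where $\alpha'$ is the only fence. There move left until just to the right of the back edge of $\alpha'$, and follow that edge up to its top. Since the step is alternating, we are now between the front edge of $\beta'$, on our left, and its back edge, on our right. At levels where $\beta'$ is the only fence, move left until just to the right of its front edge. Then continue just to the right of the front edges and treads, until we re-enter the first tread from below.

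This curve makes one full turn to the left relative to the staircase. So $[m]=C-\lambda$.

\medskip\noindent\emph{Step 3: the shears.} Reparametrize the height in $P$ near $\alpha$ and $\beta$ as follows. The fence $\alpha$ occupies the heights $[0,12]$ and $\beta$ occupies $[4,15]$. The fence before $\alpha$ ends at height $2$, and the fence after $\beta$ begins at height $13$. Let $T$ be the segment of $m$ with heights $[5,8]$.

In each tread that misses $m$, choose an interior leaf. Take it at height $1$ in the tread before $\alpha$, and at height $14$ in the tread after $\beta$. Shear each fence other than $\alpha$ and $\beta$ so that the chosen leaf of its lower tread is joined to the chosen leaf of its upper tread. Shear $\alpha$ by $f$ and $\beta$ by $h$, where
\[
f(1)=6,\quad f(3)=7,\quad f(5)=9,\quad f(t)>t\ \text{ for }0<t<12,
\]
\[
h(5)=7,\quad h(8)=14 .
\]

Follow the new boundary leaves to the right from the two endpoints of $T$.
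\begin{itemize}
\item The leaf from $8$ is raised to $14$ at the front edge of $\beta$. It then follows the chosen leaves around the whole staircase, and reaches the front edge of $\alpha$ at height $1$. Its first return to $m$ is at the point $6\in T$, in the class $C$.
\item The leaf from $5$ is raised to $7$ at the front edge of $\beta$. The next edge is the back edge of $\alpha$, which lowers it to $3$. At that height $\alpha$ is the only fence, so the leaf goes on to the front edge of $\alpha$ and is raised to $7$. Its first return to $m$ is at the point $7\in T$, in the class $\lambda$.
\end{itemize}
These leaves cross the annulus $\partial M-m$, so that annulus contains no closed leaf. By the Poincar\'e--Bendixson theorem every leaf crosses it. The boundary foliation is therefore the suspension of its return map to $m$.

Identify the universal cover of $m$ with $\R$, extending the height coordinate on $T$, and let $\sigma$ be the positive deck transformation. Let $\Theta\colon\R\to\R$ be the lift of the return map that corresponds to the class $\lambda$. Since $C=\lambda+[m]$, we have
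\[
\Theta(5)=7,\qquad \Theta(8)=\sigma(6).
\]
Let $G=[8,\sigma(5)]$ be the gap between $T$ and $\sigma(T)$. Then $\Theta(G)=[\sigma(6),\sigma(7)]$ lies strictly between $G$ and $\sigma(G)$.

\medskip\noindent\emph{Step 4: closing all the leaves.} Fix a rational $\rho\in(0,1)$ and $0<\varepsilon<\min(\rho,1-\rho)$. Because of the position of $\Theta(G)$, there is an increasing homeomorphism $\psi$ of $\R$ with
\[
\psi\circ\sigma=\psi+1,\qquad \psi(G)=[0,\varepsilon],\qquad \psi(\Theta(t))=\psi(t)+\rho\ \text{ for }t\in G .
\]
The map $\Theta'(t)=\psi^{-1}(\psi(t)+\rho)$ agrees with $\Theta$ on $G$. So $\Theta'=\Theta\circ g$, where $g$ commutes with $\sigma$ and is supported in the translates of $T$. We regard $g$ as a homeomorphism of the heights supported in $[5,8]$.

The intervals $f^j([5,8])$, $j\ge0$, are disjoint and converge to $12$. Define $\kappa$ to be $f^jgf^{-j}$ on the $j$-th interval and the identity elsewhere. This is a homeomorphism supported in $[5,12]$. It satisfies $\kappa=g\circ f\kappa f^{-1}$, that is,
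\[
\kappa f\kappa^{-1}=g f .
\]

Now shear $\beta$ by $h\circ\kappa$ instead of $h$. A boundary leaf undergoes an additional $\kappa^{-1}$ just after the back edge of $\beta$, and an additional $\kappa$ just before the front edge of $\beta$. Between these two edges, the only edge that meets the heights $[5,12]$ is the front edge of $\alpha$. Up to isotopy, the effect on the boundary foliation is therefore to replace $f$ by $\kappa f\kappa^{-1}=gf$ at that edge alone. This amounts to inserting $g$ along $T$.

The return map is now $\Theta'$, which is conjugate to translation by $\rho$. Hence all boundary leaves are circles, in the direction
\[
\lambda+\rho[m]=\rho C+(1-\rho)\lambda .
\]
The slope is $\rho$ if $n=1$, and $\rho/(1-\rho)$ if $n=0$. As $\rho$ varies, this gives every slope $r$ in the statement.

\medskip\noindent\emph{Step 5: tautness.} Cap off the boundary circles by meridian disks in $M(r)$. The core of the filling torus is a closed transversal that meets every leaf reaching $\partial M$. This includes every leaf that touches a fence, since each point of a fence is joined to $\partial M$ by an arc in its leaf.

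Any other leaf $L$ is a leaf of $\F$, and so meets a closed transversal of $\F$. If this transversal misses the fences, it is still a transversal. Otherwise, take the subarc through a point of $L$ that runs from a fence to a fence and meets none in between. Join its ends to the core by paths in leaves, and close it up by a positive arc of the core. The resulting loop consists of positive transversals and paths in leaves, so it can be perturbed to a closed transversal that meets $L$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{product}}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a Gabai polygon as in Lemma \ref{bound}. By Lemma \ref{good} it has a good post $v$, and $a_v<\tau b_v$. Proposition \ref{shear} realizes every rational slope in $(0,1)$. The same argument with the orientation of $\partial S$ reversed realizes every rational slope in $(-1,0)$. The slope $0$ is realized by Theorem \ref{gabai}(b).
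\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
By Lemma \ref{good}, the post $v$ is good for either orientation of $\partial S$. Apply Proposition \ref{shear} with the orientation for which $a_v<b_v$.
\end{proof}

\end{document}
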